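\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\MA}{MA}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}

\begin{document}

\title{The Bonnet-Myers constant of K\"ahler manifolds\\ with positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotically optimal constant in the Bonnet-Myers theorem for K\"ahler manifolds: there are K\"ahler-Einstein manifolds of complex dimension $n$ with $\Ric=g$ and diameter $(1-o(1))\pi\sqrt{2n}$. For K\"ahler orbifolds we determine the optimal diameter bound up to a bounded additive error.
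\end{abstract}

\maketitle

\section{Introduction}

A positive lower bound of the Ricci curvature controls the spectrum, the volume and the diameter of a compact manifold. A basic question is how much these bounds improve when the metric is K\"ahler. Suppose that $\Ric\geq g$ and that the complex dimension is $n$. For the spectrum the answer goes back to Lichnerowicz: the lower bound of the first eigenvalue rises from $\frac{2n}{2n-1}$ to $2$; see \cite{Fu}, and \cite{CWZ} for rigidity. For the volume, Fujita \cite{Fuj} and K. Zhang \cite{KZ} proved that $\PP^n$ is extremal. For the diameter, Myers' theorem \cite{My} gives $\pi\sqrt{2n-1}$. Under a lower bound of the bisectional curvature, Li and Wang \cite{LW} proved the sharp comparison with $\PP^n$, and Datar and Seshadri \cite{DS} studied the equality case. Under a Ricci bound alone, Liu \cite{Liu} pointed out that $\PP^n$ is not extremal: its diameter is $\pi\sqrt{(n+1)/2}$, while that of $(\PP^1)^n$ is $\pi\sqrt n$. He also proved that Myers' bound can be lowered by some $\epsilon(n)>0$ when $n\geq2$. Baudoin and Munteanu \cite{BM} later found explicit improvements, in which the gain tends to zero as $n\to\infty$.

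These results place the optimal bound between $\pi\sqrt n$ and $\pi\sqrt{2n}$, and to our knowledge even its leading term was unknown. Since the first eigenvalue gains a factor $2$, one might expect the smaller value. We show that the larger one is correct. Our approach uses the Poincar\'e inequality, as does the work of Z.L. Zhang \cite{Zh} on the K\"ahler-Ricci flow. There, the potentials of holomorphic vector fields are split off from the weighted Poincar\'e inequality, the vanishing of the Futaki invariant makes the inequality strict for the Ricci potential, and the resulting $L^2$ estimate is upgraded to a $C^0$ estimate. We estimate the deficit in a nonlinear form of the inequality, on each orbit of a $\C^*$-action, and obtain a pointwise bound for the gradient of a moment map.

Let $(M,g)$ be a compact K\"ahler manifold or orbifold with K\"ahler form $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$. Distances refer to the Riemannian metric $2\,\mathrm{Re}(g_{i\bar j}dz^i\otimes d\bar z^j)$. We write $\triangle=g^{i\bar j}\partial_i\partial_{\bar j}$ and $|\nabla F|^2=g^{i\bar j}F_iF_{\bar j}$; each is one half of its Riemannian counterpart. All $L^p$ norms are taken with respect to the normalized volume measure $\mu$. If $\Ric\geq g$, the Poincar\'e inequality reads, cf. \cite{Fu},
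\begin{equation}\label{poincare}
\int_M|\nabla F|^2d\mu\geq\int_M(F-\bar F)^2d\mu,\qquad \bar F=\int_MF\,d\mu.
\end{equation}
When $\Ric=g$, equality holds exactly for the potentials of holomorphic vector fields.

Our first result says that an integral condition on one such potential forces an almost maximal diameter.

\begin{theorem}\label{t1}
Let $(M_j,g_j)$ be compact K\"ahler manifolds of dimension $n_j\to\infty$ with $\Ric(g_j)=g_j$, and let $\tau_j$ be real functions with $\triangle\tau_j=-\tau_j$. Suppose that
\begin{itemize}
\item[(1.1)] $|\tau_j|\leq n_j$, $\max\tau_j/n_j\to1$ and $\min\tau_j/n_j\to-1$, and
\item[(1.2)] $\big\|(|\nabla\tau_j|^2-|\tau_j|-1)_+\big\|_{L^2}\to0$.
\end{itemize}
Then $\diam(M_j,g_j)/\sqrt{2n_j}\to\pi$.
\end{theorem}

We then verify these conditions on certain conic bundles over $\PP^{n-1}$. This gives the main result of the paper.

\begin{theorem}\label{t2}
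There are compact K\"ahler manifolds $(X_n,g_n)$ of complex dimension $n\geq4$ with $\Ric(g_n)=g_n$ such that
$$\lim_{n\to\infty}\frac{\diam(X_n,g_n)}{\pi\sqrt{2n-1}}=1.$$
\end{theorem}

\begin{remark}
Thus Myers' bound cannot be improved by a factor independent of the dimension, even for smooth K\"ahler-Einstein manifolds. In particular, $(\PP^1)^n$ does not have the largest diameter when $n$ is large.
\end{remark}

On the other hand, (\ref{poincare}) lowers Myers' bound by an additive constant.

\begin{theorem}\label{t3}
Let $(M,g)$ be a compact K\"ahler manifold or orbifold of dimension $n\geq2$ with $\Ric\geq g$. Define $\alpha\in(1,2)$ by $\alpha(\alpha+2n-1)=2(2n-1)$, and put $c=\frac{\alpha(\alpha-1)}{2(2n-1)}$. Then
$$\diam(M,g)<2\sqrt{2n-1}\,\arccos(c^{1/\alpha})=\pi\sqrt{2n-1}-2+O\Big(\frac{\log n}n\Big).$$
\end{theorem}

Finally, we consider orbifolds, where our construction works in each fixed dimension.

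\begin{theorem}\label{t4}
For each $n\geq2$ there is a sequence of compact K\"ahler orbifolds $(Y_m,g_m)$ of dimension $n$, each with two singular points and $\Ric(g_m)=g_m$, such that
$$\liminf_{m\to\infty}\diam(Y_m,g_m)\geq L_n:=2\sqrt{2n+2}\,\arctan\sqrt n.$$
\end{theorem}

\begin{remark}
Let $D_n$ be the supremum of the diameters of compact K\"ahler orbifolds of dimension $n$ with $\Ric\geq g$. By Theorems \ref{t3} and \ref{t4},
$$2-o(1)\leq\pi\sqrt{2n-1}-D_n\leq2\sqrt2+o(1).$$
For surfaces they give $4.68<D_2<4.87$, whereas $\pi\sqrt2\approx4.44$ and $\pi\sqrt3\approx5.44$. We do not determine the exact optimal bound in a fixed dimension; see \S 5.
\end{remark}

The paper is organized as follows. In \S 2 we prove Theorems \ref{t3} and \ref{t1}. In \S 3 we construct the K\"ahler-Einstein metrics and bound their deficit in a one-dimensional inequality. In \S 4 we deduce Theorems \ref{t2} and \ref{t4}. \S 5 contains further remarks.

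\section{Diameter and Poincar\'e inequality}

Let $(M,g)$ be a compact K\"ahler manifold or orbifold of dimension $n$ with $\Ric\geq g$, and let $P_s=e^{s\triangle}$. We use Myers' theorem, the Laplacian comparison, and the Bakry-\'Emery estimate \cite{BGL}
\begin{equation}\label{BE}
|\nabla P_sF|^2\leq P_s|\nabla F|^2.
\end{equation}
We also use Wang's Harnack inequality \cite{Wa}, which in our normalization is $(P_sF)^2(p)\leq P_s(F^2)(q)\exp\big(d(p,q)^2/(e^s-1)\big)$. Integrating it in $q$ and using $d^2\leq2\pi^2n$, we get
\begin{equation}\label{wang}
\|P_sF\|_{C^0}\leq\exp\Big(\frac{\pi^2n}{e^s-1}\Big)\|F\|_{L^2}.
\end{equation}
These facts, like (\ref{poincare}), hold on compact orbifolds with the usual proofs; see also \cite{GKMS}.

The proof of Theorem \ref{t3} is Cheng's test function argument \cite{Ch} combined with (\ref{poincare}).

\begin{proof}[Proof of Theorem \ref{t3}]
Fix $p\in M$ and put $w=\cos\big(d(p,\cdot)/\sqrt{2n-1}\big)$. Then $2|\nabla w|^2=\frac{1-w^2}{2n-1}$ almost everywhere, and $2\triangle w\geq-\frac{2n}{2n-1}w$ in the sense of distributions. On $\{w>0\}$ it follows that
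$$\triangle w^\alpha\geq\frac{\alpha(\alpha-1)w^{\alpha-2}-\alpha(\alpha+2n-1)w^\alpha}{2(2n-1)}=cw^{\alpha-2}-w^\alpha.$$
Put $r_0=\sqrt{2n-1}\arccos(c^{1/\alpha})$. Let $F_p=w^\alpha-c$ on the ball $B(p,r_0)$ and $F_p=0$ elsewhere. Since $w^{\alpha-2}>1$ on the punctured ball,
$$\int_M|\nabla F_p|^2d\mu\leq\int_MF_p\,(w^\alpha-cw^{\alpha-2})\,d\mu<\int_MF_p^2\,d\mu.$$
If $d(p,q)\geq2r_0$, then $F_p$ and $F_q$ live on disjoint open balls. A nontrivial linear combination of them with mean zero then violates (\ref{poincare}). Hence $\diam M<2r_0$. The expansion follows from $\alpha=2+O(1/n)$ and $c=\frac{1+O(1/n)}{2n-1}$.
\end{proof}

Now we turn to Theorem \ref{t1}. The following lemma collects the estimates we need.

\begin{lemma}\label{l21}
Suppose that $\Ric=g$ and $\triangle\tau=-\tau$ with $\tau$ real. Put $Q=|\nabla\tau|^2$. Then $\nabla\nabla\tau=0$, and for all $s>0$,
\begin{gather}
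\int_M|\nabla\bar\nabla\tau|^2d\mu=\int_MQ\,d\mu=\int_M\tau^2d\mu,\qquad\|Q\|_{L^3}\leq2\|Q\|_{L^1},\label{e21}\\
Q+\frac{1-e^{-s}}n\tau^2\leq e^sP_sQ,\label{e22}\\
P_s(\tau^2)-(P_s\tau)^2\leq2P_sQ.\label{e23}
\end{gather}
\end{lemma}

\begin{proof}
The equality case of (\ref{poincare}) gives $\nabla\nabla\tau=0$. So the Bochner formula becomes
$$\triangle Q=|\nabla\bar\nabla\tau|^2-Q,$$
and integration gives the identities in (\ref{e21}). Moreover $|\nabla Q|^2\leq Q|\nabla\bar\nabla\tau|^2$. Multiplying the Bochner formula by $Q^{p-1}$, for $p=2,3$, we obtain $\int|\nabla Q^{p/2}|^2\leq\frac p4\int Q^p$. By (\ref{poincare}),
$$\Big(1-\frac p4\Big)\int Q^p\leq\Big(\int Q^{p/2}\Big)^2.$$
Thus $\int Q^2\leq2(\int Q)^2$ and $\int Q^3\leq4\int Q\int Q^2\leq8(\int Q)^3$.

Next, $|\nabla\bar\nabla\tau|^2\geq\tau^2/n$ and $P_r\tau=e^{-r}\tau$, so
$$\frac d{dr}(e^rP_rQ)=e^rP_r|\nabla\bar\nabla\tau|^2\geq\frac{e^r}n(P_r\tau)^2=\frac{e^{-r}}n\tau^2.$$
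This gives (\ref{e22}), and also $P_rQ\leq e^{s-r}P_sQ$ for $r\leq s$. Finally,
$$P_s(\tau^2)-(P_s\tau)^2=2\int_0^sP_r|\nabla P_{s-r}\tau|^2dr=2\int_0^se^{-2(s-r)}P_rQ\,dr\leq2P_sQ.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
We drop the index $j$. Fix $K\geq1$ and define $s$ by $e^s=1+n/K$. For this choice the factor in (\ref{wang}) is $e^{\pi^2K}$, which does not depend on $n$. So by (1.2), for large $j$,
$$P_sQ\leq P_s|\tau|+2\quad\text{on }M.$$
Put $A=P_sQ$ and $a=|P_s\tau|=e^{-s}|\tau|\leq K$. By (\ref{e23}), $P_s|\tau|\leq a+\sqrt{2A}$, so $A\leq a+2+\sqrt{2A}$. Since $\sqrt{2A}\leq A/2+1$, we first get $A\leq8K$, and then $A\leq a+6\sqrt K$. We insert this in (\ref{e22}) and use $e^{-s}\tau^2/n\leq K$:
$$Q\leq|\tau|-\frac{\tau^2}n+K+6\sqrt K\Big(1+\frac nK\Big).$$
Hence, with $x=|\tau|/n$, we have $Q\leq n\big(x(1-x)+7K^{-1/2}\big)$ everywhere on $M$ for large $j$.

The Riemannian norm of $d\tau$ is $\sqrt{2Q}$. Integrating along any curve from a minimum point to a maximum point of $\tau$, and using (1.1), we find
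$$\liminf_{j\to\infty}\frac{\diam M_j}{\sqrt{2n_j}}\geq\int_0^1\frac{dx}{\sqrt{x(1-x)+7K^{-1/2}}}.$$
The right side tends to $\pi$ as $K\to\infty$. Myers' theorem gives the opposite inequality.
\end{proof}

\section{Conic bundles and Futaki invariant}

Fix integers $n\geq2$ and $m$ with $3m>2n$. Let $B=\PP^{n-1}$, with homogeneous coordinates $z\in\C^n$. Put $\ell=\log\|z\|^2$ and $\omega_B=\ddb\ell$, and let $\sigma$ be the normalized volume measure of $\omega_B$. To a homogeneous polynomial $f$ of degree $2m$ we attach the function
$$h=\frac1{2m}\log|f|^2-\ell$$
on $B$. We first choose $f$ so that $h$ is almost constant.

\begin{lemma}\label{l31}
There is an $f$ with smooth zero divisor $Z\subset B$ such that $\sup h=0$, $\int_Be^{-3mh/2}d\sigma<\infty$, and
$$\frac1n\log\int_Be^{-nh}d\sigma\leq\epsilon_m:=\frac{\log(600m^3)}{2m}.$$
\end{lemma}

\begin{proof}
We evaluate $|f|$ on the unit sphere. Take a unitarily invariant Gaussian random polynomial, normalized so that $f(z)$ is a standard complex Gaussian for each unit vector $z$. The expectations of $\int|f|^{2n}d\sigma$ and $\int|f|^{-3/2}d\sigma$ are $n!$ and $\Gamma(1/4)<4$. By Markov's inequality and Bertini's theorem, some $f$ has smooth $Z$ and satisfies
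$$\int_B|f|^{2n}d\sigma\leq3\,n!,\qquad\int_B|f|^{-3/2}d\sigma\leq12.$$
The space of forms of degree $2mn$ has dimension at most $(3mn)^n$, and its Bergman function is constant. Applying this to $f^n$ gives $\sup|f|^2\leq3mn(3\,n!)^{1/n}\leq9mn^2$. After dividing $f$ by $\sup|f|$, we have $\sup h=0$ and $\int e^{-3mh/2}d\sigma\leq12(9mn^2)^{3/4}$. Since $n<3m/2$, Jensen's inequality finishes the proof.
\end{proof}

Fix such an $f$, and let
$$U=\{(x_+,x_-,z)\in\C^2\times(\C^n\setminus0):\ x_+x_-=f(z)\}/\C^*,$$
where $x_\pm$ have weight $m$ and $z$ has weight $1$. We use two compactifications $M$ of $U$, each with an associated number $b$.
\begin{itemize}
\item[(X)] For $m<n$, let $X=\{x_+x_-=x_0^2f(z)\}$ in the $\PP^2$-bundle over $B$ whose coordinates $z,x_\pm,x_0$ have bidegrees $(1,0),(m,1),(0,1)$. It is smooth because $Z$ is. By adjunction $-K_X=\mathcal O(n,1)$, which is ample because $n>m$. Put $b=m$.
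\item[(Y)] Let $Y=\{x_+x_-=f(z)\}\subset\PP(m,m,1,\dots,1)$. It is an orbifold with two singular points of type $\frac1m(1,\dots,1)$, and $-K_Y=\mathcal O(n)$. Put $b=n$.
\end{itemize}
The manifolds $X$ were introduced by Casagrande and Druel \cite{CD}. Their K-stability is studied in \cite{CGFKM,Ma}, and in \cite{Ma} it is reduced to that of a log Fano pair on the base. Proposition \ref{p34} below is a quantitative analytic version of such a reduction.

The vector field $\xi=m(x_+\partial_{x_+}-x_-\partial_{x_-})$ generates a $\C^*$-action on $M$. Let $G$ be the group generated by its circle and by the involution $x_+\leftrightarrow x_-$. The involution reverses $\xi$, so the Futaki invariant of $\xi$ vanishes. Put
$$t_\pm=\frac1m\log|x_\pm|^2-\ell,\qquad t=\frac{t_+-t_-}2,\qquad\text{so that}\quad t_\pm=h\pm t.$$
Over $\{z_n=1\}$, the form $\frac{dx_+}{x_+}\wedge dz_1\wedge\dots\wedge dz_{n-1}$ trivializes $K_U$. In such trivializations a metric on $-K_M$ has weight $n\ell+\varphi$, where $\varphi$ is a function on $U$. From the descriptions of $-K_M$ above, the function
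$$\varphi_{\rm ref}=\frac bm\log(1+e^{mt_+}+e^{mt_-})$$
defines a continuous metric on $-K_M$ in both cases.

Let $\cH$ be the set of $G$-invariant $\varphi$ that define smooth metrics on $-K_M$ with positive curvature $\omega_\varphi=\ddb(n\ell+\varphi)$. Over $B\setminus Z$ we regard $\varphi\in\cH$ as a function of $(t,z)$. It is even and strictly convex in $t$, and $\varphi-b(|t|+h)_+$ is bounded. The volume form on $M$ defined by the metric pushes forward to a constant multiple of $e^{-\varphi}dt\,d\sigma$.

The function $\tau=\partial_t\varphi$ extends smoothly to $M$ as the moment map of $\xi$, and its range is $[-b,b]$. In the local coordinate $\frac1m\log x_+$, the field $\xi$ is a coordinate field. Therefore
\begin{equation}\label{e31}
\nabla\tau=\xi,\qquad Q=|\nabla\tau|^2=\partial_t^2\varphi.
\end{equation}

For a K\"ahler potential $v$ on $(B,\omega_B)$, let $\MA(v)$ be its normalized volume measure. Let $\cE$ be the Monge-Amp\`ere energy, that is, the primitive of $\MA$ with $\cE(0)=0$. It extends to bounded $\omega_B$-psh functions, is concave and increasing, and satisfies $\cE(v+C)=\cE(v)+C$. Let $\rho$ be the probability density on $[-b,b]$ proportional to $(n-|y|)^{n-1}$, and write $\varphi^*(y,z)=\sup_t\big(yt-\varphi(t,z)\big)$. The next lemma is the standard description of symplectic reduction by the Legendre transform; cf. \cite{Ki}.

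\begin{lemma}\label{l32}
Let $\varphi\in\cH$ and $0<|y|<b$. There is a smooth K\"ahler potential $v_y$ on $B$ such that
\begin{equation}\label{e32}
\varphi^*(y,\cdot)=-(n-|y|)v_y-|y|h,
\end{equation}
and $(n-|y|)v_y$ is bounded uniformly in $y$. The map $(\tau,z)$ pushes the normalized volume of $\omega_\varphi$ forward to $\rho(y)\,dy\,\MA(v_y)$. Moreover,
$$\cE_M(\varphi):=\int_{-b}^b(n-|y|)\,\cE(v_y)\,\rho(y)\,dy$$
is, up to a constant, the Monge-Amp\`ere energy of $M$.
\end{lemma}

\begin{proof}
By symmetry, assume $y>0$. The set $U\cap\{x_+\neq0\}$ is a $\C^*$-bundle over all of $B$. On each fibre, $\tau$ increases strictly with $t_+$. Its range is $(-b,b)$ over $B\setminus Z$. Over $Z$ its range is $(0,b)$, because the fibre ends at the fixed point $x_+=x_-=0$, where $\tau=0$. So the function $v_y$ defined by
$$(n-y)v_y=\inf_{t_+}(\varphi-yt_+)$$
is smooth on $B$, and (\ref{e32}) holds. The function $b(|t|+h)_+$ has Legendre transform $-|y|h$, because $h\leq0$. This gives the uniform bound.

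Put $\phi=n\ell+\varphi$ and $s=\frac1m\log|x_+|^2$. Then $(n-y)(\ell+v_y)=\inf_s(\phi-ys)$. The complex Hessian of this function is the Schur complement $\phi_{i\bar j}-\phi_{is}\phi_{s\bar j}/\phi_{ss}$, evaluated on $\{\tau=y\}$. So it is positive, and its determinant times $\phi_{ss}$ is the full determinant of $\phi$. Since $\phi_{ss}\,ds=d\tau$ along the fibres, the formula for the volume follows.

Finally, if $\varphi$ varies with velocity $\dot\varphi$, then $(n-|y|)v_y$ varies with velocity $\dot\varphi|_{\tau=y}$. By the volume formula, the derivative of $\cE_M$ is the average of $\dot\varphi$ with respect to $\omega_\varphi^n$.
\end{proof}

The measure $\rho\,dy$ satisfies $\int_{|y|>x}\rho\,dy\leq(1-x/n)^n\leq e^{-x}$. Hence
\begin{equation}\label{e33}
\kappa:=\int|y|\rho\,dy\leq1,\qquad\int y^2\rho\,dy\leq2,\qquad\int|y|^3\rho\,dy\leq6.
\end{equation}
Since $\int y\rho\,dy=0$, which is the vanishing of the Futaki invariant, the even function
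$$\Theta(y)=\frac1{\rho(y)}\int_y^by'\rho(y')\,dy'$$
vanishes at both $\pm b$. It is Lipschitz, it is positive on $(-b,b)$, and its zeros are simple. A direct integration gives
\begin{equation}\label{e34}
\Theta(y)\leq\frac{(1+|y|)(n-|y|)}{n+1}\leq1+|y|,
\end{equation}
and the first inequality is an equality when $b=n$.

Let $\chi$ be the even convex function on $\R$ defined by $\chi''=\Theta(\chi')$, $\chi'(0)=0$ and $e^{-\chi(0)}=\rho(0)\Theta(0)$. Then $\chi'$ maps $\R$ onto $(-b,b)$, and $\chi-b|t|$ has a finite limit at infinity. From $(\rho\Theta)'=-y\rho$ we get $e^{-\chi}=\rho(\chi')\chi''$. So $\chi'$ pushes $e^{-\chi}dt$ forward to $\rho\,dy$.

For an even convex function $\psi$ on $\R$ with $\psi-b|t|$ bounded, define
$$\delta(\psi)=\int_{-b}^b(\psi^*-\chi^*)\rho\,dy-\log\int_\R e^{-\psi}dt.$$
The second variation of $\delta$ at $\chi$ in a direction $F$ is
$$\int\frac{F'^2}{\chi''}e^{-\chi}dt-\int(F-\bar F)^2e^{-\chi}dt,$$
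where $\bar F$ is the mean of $F$ for $e^{-\chi}dt$. This is the deficit in the weighted Poincar\'e inequality. Modulo constants, its kernel is spanned by the holomorphic potential $\chi'$, which is odd. The next lemma is the corresponding strict inequality for even functions. The inequality $\delta\geq0$ is known \cite{BB,CK}; the proof of the remainder is the transport argument of \cite{Ta}, cf. \cite{Sa}.

\begin{lemma}\label{l33}
Let $S$ be the odd increasing map that pushes $e^{-\chi}dt$ forward to $e^{-\psi}dt/\int e^{-\psi}$. Then
$$\delta(\psi)\geq\int_\R(S'-1-\log S')e^{-\chi}dt\geq0.$$
\end{lemma}

\begin{proof}
Adding a constant to $\psi$ does not change $\delta$, so we may assume $\int e^{-\psi}=1$. Then $\psi(S)=\chi+\log S'$. We have $\psi^*(\chi')\geq\chi'S-\psi(S)$ and $\chi^*(\chi')=\chi't-\chi$. Hence
$$(\psi^*-\chi^*)(\chi')\geq\chi'S-\chi't-\log S'.$$
Integrate against $e^{-\chi}dt$. By Tonelli's theorem on each half-line, $\int\chi'Se^{-\chi}=\int S'e^{-\chi}$ and $\int\chi'te^{-\chi}=1$. The lemma follows.
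\end{proof}

We recall two facts about the Ding functional. With the opposite sign to the usual one, and up to a constant, it is
$$\cF(\varphi)=\cE_M(\varphi)+\log\int e^{-\varphi}dt\,d\sigma.$$
\begin{itemize}
\item[(a)] Suppose that $\cF(\varphi)\leq-\epsilon\big(\sup(\varphi-\varphi_{\rm ref})-\cE_M(\varphi)\big)+C$ on $\cH$ for some $\epsilon>0$. Then some $\varphi\in\cH$ is K\"ahler-Einstein. This follows from Aubin's continuity method, whose solutions are $G$-invariant; see \cite{DT}, \cite[Ch. 6]{Ti}, and \cite[\S 6]{DK} for the method on orbifolds.
\item[(b)] On a Fano manifold or orbifold, a K\"ahler-Einstein potential maximizes $\cF$ among bounded psh metrics \cite{DT,Be,BBEGZ}.
\end{itemize}
On $B$, fact (b) says that every bounded $\omega_B$-psh function $v$ satisfies
\begin{equation}\label{e35}
\int_Be^{-nv}d\sigma\leq e^{-n\cE(v)}.
\end{equation}

\begin{proposition}\label{p34}
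There is a $\varphi\in\cH$ with $\Ric(\omega_\varphi)=\omega_\varphi$. Normalize it so that $\mu$ pushes forward to $e^{-\varphi}dt\,d\sigma$, and let $\nu$ be the image of $\mu$ on $B$. Then
$$\int_B\delta\big(\varphi(\cdot,z)\big)\,d\nu(z)\leq\epsilon_m.$$
\end{proposition}

\begin{proof}
For any $\varphi\in\cH$, define $\bar v$ by $(n-\kappa)\bar v=\int(n-|y|)v_y\,\rho\,dy$. It is a bounded $\omega_B$-psh function. By (\ref{e32}) and the concavity of $\cE$,
\begin{equation}\label{e36}
\int\varphi^*\rho\,dy=-(n-\kappa)\bar v-\kappa h,\qquad(n-\kappa)\cE(\bar v)\geq\cE_M(\varphi).
\end{equation}

\emph{Existence.} In this step the constants may depend on $M$. Define $v_0$ by $nv_0=\varphi(0,\cdot)$. Restricting $\varphi$ to $\{x_+=x_-\}$ shows that $v_0$ is continuous and $\omega_B$-psh. We have $\varphi\leq nv_0+b|t|$. By the compactness of normalized quasi-psh functions, $\sup_M(\varphi-\varphi_{\rm ref})$ exceeds the supremum over a fixed small ball by at most a constant. Hence
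\begin{equation}\label{e37}
\sup_M(\varphi-\varphi_{\rm ref})\leq n\sup v_0+C.
\end{equation}

Fix $z\notin Z$ and $\epsilon\in(0,1)$, and put
$$\psi(t)=\epsilon nv_0(z)+(1-\epsilon)\varphi\Big(\frac t{1-\epsilon},z\Big).$$
Then $\psi^*=(1-\epsilon)\varphi^*-\epsilon nv_0$. Also $\int e^{-\psi}dt\geq(1-\epsilon)\int e^{-\varphi}dt$, because $\varphi\geq nv_0$. We apply $\delta(\psi)\geq0$, integrate over $B$, and use (\ref{e36}):
$$\int e^{-\varphi}dt\,d\sigma\leq C\int_B(e^{-n\bar v})^{\theta_1}(e^{-3mh/2})^{\theta_2}(e^{-\alpha_0v_0})^{\theta_3}d\sigma.$$
Here $\alpha_0>0$ is smaller than Tian's $\alpha$-invariant of $(B,\omega_B)$, and
$$\theta_1=(1-\epsilon)\Big(1-\frac\kappa n\Big),\qquad\theta_2=(1-\epsilon)\frac{2\kappa}{3m},\qquad\theta_3=\frac{\epsilon n}{\alpha_0}.$$
Since $3m>2n$, we have $\theta_1+\theta_2+\theta_3\leq1$ for small $\epsilon$. H\"older's inequality, (\ref{e35}), (\ref{e36}) and Lemma \ref{l31} then give
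$$\log\int e^{-\varphi}dt\,d\sigma\leq-(1-\epsilon)\cE_M(\varphi)-\epsilon n\sup v_0+C.$$
Together with (\ref{e37}), this is the hypothesis of (a).

\emph{The estimate.} Let $\varphi$ be the normalized K\"ahler-Einstein potential. We compare it with
$$\varphi_0=\chi\big(\max\{t_+,t_-,0\}\big)=\chi\big((|t|+h)_+\big).$$
The weight $n\ell+\varphi_0$ is the supremum, over $0\leq y\leq b$ and both signs, of the psh functions $\frac ym\log|x_\pm|^2+(n-y)\ell-\chi^*(y)$. The difference $\varphi_0-\varphi_{\rm ref}$ extends continuously to $M$. So $\varphi_0$ defines a continuous psh metric on $-K_M$. By Richberg's theorem and averaging over $G$, it is a uniform limit of elements of $\cH$. The formula for $\cE_M$ in Lemma \ref{l32} is continuous under uniform limits, so it applies to $\varphi_0$.

Since $h\leq0$, we have $\varphi_0^*=\chi^*-|y|h$ and $\varphi_0\leq\chi(t)$. The first relation gives $\cE_M(\varphi_0)=-\int\chi^*\rho\,dy$. The second gives $\int e^{-\varphi_0}dt\,d\sigma\geq1$. By (b),
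\begin{equation}\label{e38}
\cE_M(\varphi)=\cF(\varphi)\geq\cF(\varphi_0)\geq-\int\chi^*\rho\,dy.
\end{equation}
Now $d\nu=(\int e^{-\varphi}dt)\,d\sigma$. Using the definition of $\delta$, H\"older's inequality, (\ref{e35}), (\ref{e36}) and (\ref{e38}), we obtain
\begin{align*}
\int_Be^{\delta(\varphi(\cdot,z))}d\nu&=e^{-\int\chi^*\rho}\int_Be^{-(n-\kappa)\bar v-\kappa h}d\sigma\\
&\leq e^{-\int\chi^*\rho}\,e^{-(n-\kappa)\cE(\bar v)}\Big(\int_Be^{-nh}d\sigma\Big)^{\kappa/n}\leq e^{\kappa\epsilon_m}.
\end{align*}
Jensen's inequality and $\kappa\leq1$ complete the proof.
\end{proof}

\section{Moment map and strict Poincar\'e inequality}

We now consider sequences $M_j$ of one of the following two kinds, with the K\"ahler-Einstein metrics of Proposition \ref{p34}.
\begin{itemize}
\item[(A)] $M_j=X$, with $m_j=n_j-1$ and $n_j\to\infty$.
\item[(B)] $M_j=Y$, with $n$ fixed and $m_j\to\infty$.
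\end{itemize}
In both cases $\epsilon_{m_j}\to0$. In case (B), the functions $\rho_j,\Theta_j,\chi_j$ do not depend on $j$. In case (A), $\rho_j\to\frac12e^{-|y|}$ and $\Theta_j\to1+|y|$ locally uniformly. So in both cases $\chi_j$ converges in $C^2_{\rm loc}(\R)$ to a function $\chi_\infty$ with $\chi_\infty''=\Theta_\infty(\chi_\infty')>0$ and $\int e^{-\chi_\infty}dt=1$.

\begin{lemma}\label{l41}
Let $\psi_j$ be smooth even functions on $\R$ with $\psi_j''>0$, $\psi_j-b_j|t|$ bounded and $\int e^{-\psi_j}dt=1$. Suppose that $\delta_j(\psi_j)\to0$ and that
$$\int_\R\big((\log\psi_j'')'\big)^2e^{-\psi_j}dt\leq A$$
for a constant $A$. Then $\int\min\{1,|\psi_j''-\Theta_j(\psi_j')|\}\,e^{-\psi_j}dt\to0$.
\end{lemma}

\begin{proof}
By Lemma \ref{l33}, the transport maps satisfy $S_j'\to1$ in $L^1_{\rm loc}$. As $S_j(0)=0$, they converge locally uniformly to the identity. Hence $\int_0^te^{-\psi_j}\to\int_0^te^{-\chi_\infty}$ for every $t>0$. These primitives are concave on $(0,\infty)$, so their derivatives converge. Thus $\psi_j\to\chi_\infty$ pointwise on $\R\setminus\{0\}$, and by convexity in $C^1_{\rm loc}(\R)$.

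On a compact interval $I$, the weights $e^{-\psi_j}$ are therefore bounded below, and the functions $\log\psi_j''$ are uniformly $\frac12$-H\"older. They are also uniformly bounded, because $\int_I\psi_j''\to\int_I\chi_\infty''>0$. By the Arzel\`a-Ascoli theorem, $\psi_j\to\chi_\infty$ in $C^2_{\rm loc}$. Consequently $\psi_j''-\Theta_j(\psi_j')\to0$ locally uniformly. The measures $e^{-\psi_j}dt$ are tight, and the lemma follows.
\end{proof}

\begin{proposition}\label{p42}
In both cases, the moment maps satisfy $\triangle\tau_j=-\tau_j$, and
$$\big\||\nabla\tau_j|^2-\Theta_j(\tau_j)\big\|_{L^2}\to0.$$
\end{proposition}

\begin{proof}
We drop the index $j$ where possible. In the coordinates used for (\ref{e31}), the K\"ahler-Einstein equation says that the complex Hessian of $n\ell+\varphi$ has determinant a constant times $e^{-n\ell-\varphi}$. Applying $\xi$ to its logarithm gives $\triangle\tau=-\tau$. By Lemma \ref{l32}, the law of $\tau$ is $\rho\,dy$. So (\ref{e21}), (\ref{e33}) and (\ref{e34}) give
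\begin{equation}\label{e41}
\int_M|\nabla\bar\nabla\tau|^2d\mu\leq2,\qquad\|Q\|_{L^3}\leq4,\qquad\|\Theta(\tau)\|_{L^3}\leq3.
\end{equation}

For $z\in B\setminus Z$, let $\psi_z$ be $\varphi(\cdot,z)$ plus the constant that makes $e^{-\psi_z}dt$ a probability measure. Then $\mu$ pushes forward to $e^{-\psi_z}dt\,d\nu(z)$, and $\psi_z'=\tau$, $\psi_z''=Q$. We have $\partial_tQ=\tau_{i\bar k}\xi^i\overline{\xi^k}$ and $|\xi|^2=Q$. Hence $|\partial_t\log Q|\leq|\nabla\bar\nabla\tau|$, and
$$\int_B\Big(\int_\R\big((\log\psi_z'')'\big)^2e^{-\psi_z}dt\Big)d\nu(z)\leq2.$$
Fix $A>0$. Let $\Omega_j$ be the set of $z$ for which the inner integral is at most $A$ and $\delta(\psi_z)\leq\sqrt{\epsilon_{m_j}}$. By Proposition \ref{p34} and Markov's inequality,
$$\nu(B\setminus\Omega_j)\leq\frac2A+\sqrt{\epsilon_{m_j}}.$$
Lemma \ref{l41} applies to $\psi_{z_j}$ for every choice of points $z_j\in\Omega_j$, so its conclusion holds uniformly on $\Omega_j$. Therefore
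$$\limsup_{j\to\infty}\int_{M_j}\min\{1,|Q-\Theta(\tau)|\}\,d\mu\leq\frac2A.$$
As $A$ is arbitrary, $Q-\Theta(\tau)\to0$ in measure. The $L^3$ bounds in (\ref{e41}) upgrade this to convergence in $L^2$.
\end{proof}

We can now prove the two remaining theorems.

\begin{proof}[Proof of Theorem \ref{t2}]
For $n\geq4$ and $m=n-1$ we have $3m>2n$. Let $X_n$ be the manifold $X$ with the metric of Proposition \ref{p34}. The range of $\tau$ is $[-(n-1),n-1]$, which gives (1.1). Proposition \ref{p42} and (\ref{e34}) give (1.2). So Theorem \ref{t1} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Let $Y_m$ be the orbifold $Y$ with the metric of Proposition \ref{p34}. Here $\tau$ has range $[-n,n]$, and $\Theta(y)=\frac{(1+|y|)(n-|y|)}{n+1}$. The substitution $1+|y|=(n+1)\sin^2\theta$ gives
$$\int_{-n}^n\frac{dy}{\sqrt{2\Theta(y)}}=L_n.$$
Given $\eta>0$, choose a smooth function $\Phi$ on $[-n,n]$ with $2\Phi'^2\Theta\leq1$ and $\Phi(n)-\Phi(-n)\geq L_n-\eta$. Put $F=\Phi(\tau)$.

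By (\ref{e22}), (\ref{wang}) and (\ref{e41}), $Q\leq eP_1Q\leq C(n)$. So $\triangle F=\Phi''(\tau)Q-\tau\Phi'(\tau)$ is bounded by a constant $C_1$ independent of $m$, and $\|P_sF-F\|_{C^0}\leq C_1s$. Fix $s>0$. By (\ref{BE}), (\ref{wang}) and Proposition \ref{p42},
$$2|\nabla P_sF|^2\leq P_s\big(2\Phi'(\tau)^2Q\big)\leq1+2\sup\Phi'^2\cdot P_s|Q-\Theta(\tau)|\leq1+o(1)$$
uniformly on $Y_m$ as $m\to\infty$. Thus $P_sF$ is $(1+o(1))$-Lipschitz, and its oscillation is at least $L_n-\eta-2C_1s$. Hence
$$\liminf_{m\to\infty}\diam Y_m\geq L_n-\eta-2C_1s.$$
Let $s\to0$ and then $\eta\to0$.
\end{proof}

\section{Further remarks}

\begin{remark}
The high degree of $f$ is essential. For $m=1$, the variety $Y$ is the quadric. Its moment map also has range $[-n,n]$, but its diameter is only $\pi\sqrt n$. So condition (1.2) cannot be removed from Theorem \ref{t1}.
\end{remark}

\begin{remark}
The following picture motivated the construction, although we neither prove nor use it. As $m\to\infty$, the circle orbits of $Y_m$ should collapse while the fixed divisor $Z$ equidistributes. The limit should consist of two copies of a geodesic ball in $\PP^n$, each divided by $S^1$, glued along their boundaries. Calabi-type metrics joined along a fixed divisor also occur in the collapsing constructions of \cite{HSVZ}.
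\end{remark}

\begin{remark}
The number $L_n/2$ is the radius of the geodesic ball in $\PP^n$, with $\Ric=g$, on which the first Dirichlet eigenvalue of $-\triangle$ is $1$. If Cheng's eigenvalue comparison held for K\"ahler orbifolds with $\PP^n$ as the model, the proof of Theorem \ref{t3} would give $D_n=L_n$. We do not know whether this equality is true. We also do not know whether the error in Theorem \ref{t2} can be made bounded, as it can for orbifolds.
\end{remark}

\end{document}
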